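\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{eg}{Example}

\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\thit}{t_{\rm H}}
\newcommand{\re}{\operatorname{Re}}

\title{On the extremal eigenvalues of directed graphs and the mixing of nonreversible Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative Perron--Frobenius theorem with absolute constants. Let $P$ be any irreducible Markov chain, reversible or not, and let $\gamma$ be the second smallest singular value of $I-P$. The eigenvalues of $P$ within $c\gamma$ of the unit circle are simple and well separated, and they describe $P^t$ up to an error $Ce^{-c\gamma t}$. It follows that $\gamma$ and the eigenvalues determine the $L^2$ relaxation time up to absolute constants. It also follows that hitting times of large sets and the eigenvalues determine the total variation mixing time up to the logarithm of the hitting time, and this factor is optimal. We extend an observation of Breuillard, Green, Guralnick and Tao to directed vertex-transitive graphs, with optimal exponents. Finally, we show that a Markov semigroup converges exponentially in $L^2$ as soon as the spectrum of its generator has a gap.
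\end{abstract}

\section{Introduction}

A basic question of spectral graph theory is how much the eigenvalues of a graph say about the random walk on it. Let $P$ be the transition matrix of an irreducible Markov chain on a finite set $V$ with $|V|\geq2$, for instance the normalized adjacency matrix $D^{-1}A$ of a strongly connected directed graph. Let $m$ be its stationary distribution and put $Ef=m(f)\mathbf 1$. All norms are those of $L^2(m)$. We write $\rho$ for the largest modulus of an eigenvalue other than $1$, and $\trel=1/(1-\rho)$.

For an undirected graph we have $\|P^t-E\|=\rho^t$, and Li and Liu \cite{LL} proved that a graph which expands has at most one eigenvalue close to $-1$. For a directed graph $P$ need not be normal, and the eigenvalues can be misleading. On the de Bruijn graph with vertex set $\{0,1\}^k$ we have $\rho=0$, although $\|P^t-E\|=1$ for all $t<k$. We show that one further number repairs this, namely Chatterjee's singular value gap \cite{Ch}
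\[
\gamma=\inf\{\|f-Pf\| : m(f)=0,\ \|f\|=1\}.
\]
It satisfies $\gamma\geq h^2/2$, where $h$ is the edge-expansion.

\begin{theorem}\label{main}
Let $\Lambda$ be the set of eigenvalues $\lambda$ of $P$ with $|\lambda|\geq1-10^{-4}\gamma$. They are algebraically simple, and any two of them are at distance at least $\gamma/40$. Their spectral projections $E_\lambda$ satisfy
\begin{equation}\label{uncond}
\Big\|\sum_{\lambda\in\Lambda}a_\lambda E_\lambda\Big\|\leq300\max_{\lambda\in\Lambda}|a_\lambda|
\end{equation}
for all complex numbers $a_\lambda$, and for every integer $t\geq0$,
\begin{equation}\label{expansion}
\Big\|P^t-\sum_{\lambda\in\Lambda}\lambda^tE_\lambda\Big\|\leq602\,e^{-10^{-6}\gamma t}.
\end{equation}
In particular,
\begin{equation}\label{decay}
\max\{\rho^t,\,1-\gamma t\}\leq\|P^t-E\|\leq300\,\rho^t+602\,e^{-10^{-6}\gamma t}.
\end{equation}
\end{theorem}

We have not optimized the constants. What matters is that they do not depend on the chain or on the number of states. Below, $c$ and $C$ are positive absolute constants, and $\asymp$ denotes equality up to such constants. If $t_2$ is the first time at which $\|P^t-E\|\leq1/2$, then (\ref{decay}) gives
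\begin{equation}\label{t2}
t_2\asymp\frac1\gamma+\trel .
\end{equation}
De Bruijn graphs and complete bipartite graphs show that both terms are needed. Positivity of $P$ is essential too. If $S$ is the nilpotent shift on $\mathbb C^k$, the contraction $T=-(I+S)/2$ has spectrum $\{-1/2\}$ and satisfies $\|f-Tf\|\geq\|f\|$, yet $\|T^t\|\geq1-t/(2\sqrt k)$.

Our first application concerns total variation. Let $\tau_A$ be the first time $t\geq0$ at which the chain is in $A$, and put
\begin{align*}
\thit&=\max\{\mathbb E_x\tau_A : x\in V,\ m(A)\geq1/2\},\\
\tmix&=\min\{t : \|P^t(x,\cdot)-m\|_{\rm TV}\leq1/4\ \text{ for all }x\in V\}.
\end{align*}

\begin{theorem}\label{tv}
Every finite irreducible Markov chain satisfies
\begin{equation}\label{tveq}
\frac16(\thit+\trel)\leq\tmix\leq C(\thit+\trel)\log(2\thit).
\end{equation}
There are chains with arbitrarily large $\thit$ that attain the upper bound up to a constant factor.
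\end{theorem}

For reversible chains, $\tmix\asymp\thit+\trel$ follows from the work of Basu, Hermon and Peres \cite{BHP}, which refines theorems of Aldous \cite{Al}, Oliveira \cite{Ol} and Peres and Sousi \cite{PS}. Theorem \ref{tv} determines what survives without reversibility. The loss is the logarithm of a hitting time, however large the state space is.

The second application is the directed form of the observation of Breuillard, Green, Guralnick and Tao \cite[Proposition E.1]{BGGT} that one-sided expansion of a non-bipartite Cayley graph forces two-sided expansion.

\begin{corollary}\label{transitive}
Let $G$ be a finite, strongly connected, aperiodic, vertex-transitive directed graph with out-degree $d$ and edge-expansion $h$. Put $\eta=\min\{h^4,h^2/d\}$. Then
\begin{equation}\label{transeq}
1-\rho\geq c\,\eta\qquad\text{and}\qquad\|P^t-E\|\leq Ce^{-c\eta t}.
\end{equation}
Both terms in the minimum are of optimal order.
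\end{corollary}

Our proof of Theorem \ref{main} also works on general state spaces and in continuous time. In Section \ref{semigroups} we deduce that a Markov semigroup converges exponentially fast in $L^2$ if and only if the spectrum of its generator on mean-zero functions lies in a half-plane $\re\lambda\leq-\delta<0$. For general contraction semigroups the spectrum is not enough, as Zabczyk \cite{Za} showed, and one needs a resolvent bound along the whole imaginary axis.

For undirected graphs, quantitative forms of the observation in \cite{BGGT} were obtained in \cite{Bi,MRT,Sa,HL,LL}; see also \cite{BHSV}. The best current result is due to Ding, Hu, Liu and Zhou \cite{DHLZ}. If $\mu_1\geq\dots\geq\mu_n$ are the normalized adjacency eigenvalues, they prove the sharp inequality $1+\mu_{n-k+1}\geq(1-\mu_k)/4$. They deduce $1+\mu_n\geq\min\{2/d,(1-\mu_2)/4\}$ for connected non-bipartite vertex-transitive graphs. These works concern symmetric matrices, and for undirected graphs their constants are much better than ours.

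Without symmetry, bounds in terms of the eigenvalues alone must depend on the number of states \cite{Je,MS}. The usual remedy is to pass to the singular values of $P$ \cite{Fi}, which may all fail to show a gap when the chain is not lazy, or to those of all powers of $P$, as in Paulin's pseudo-spectral gap \cite{Pa}. The latter is comparable to $1/t_2$, so (\ref{t2}) identifies it with $\min\{\gamma,1-\rho\}$ up to constants. Chatterjee \cite{Ch} showed that $1/\gamma$ is the time scale on which empirical averages converge. The lower bounds in (\ref{decay}) and (\ref{tveq}) are known; see \cite{Ch,EL,LP}. A qualitative ancestor of Theorem \ref{main} is the theorem of Niiro and Sawashima \cite{NS}: if the spectral radius of an irreducible positive operator is a pole of the resolvent, then its peripheral spectrum consists of poles. We know of no earlier quantitative version with absolute constants.

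The proof starts from the observation of Li and Liu \cite{LL} that an eigenfunction whose eigenvalue is close to $-1$ has almost constant modulus. We apply this idea to a resolvent $K_z$ of $P$ taken near an arbitrary point $z$ of the unit circle. A complex plane cannot consist only of functions of almost constant modulus, so $K_z$ shrinks all areas by a fixed factor. For such an operator every approximate fixed vector comes from a true eigenvalue, which is simple and well conditioned. After these eigenvalues are split off, the resolvent of $P$ is bounded on the whole circle, and Parseval's identity gives the decay.

\section{Preliminaries}

Let $(\Omega,m)$ be a probability space. We work in the complex space $L^2=L^2(m)$, and assume that its subspace $L^2_0$ of mean-zero functions is nonzero. A \emph{Markov operator} is a linear contraction $P$ of $L^2$ that preserves nonnegative functions and satisfies $P\mathbf1=P^*\mathbf1=\mathbf1$. It commutes with $E$ and satisfies $|Pf|\leq P|f|$. We define $\gamma\in[0,2]$ as above, and let $\rho$ be the supremum of the moduli of the eigenvalues of $P$ on $L^2_0$, with $\rho=0$ if there are none. We will prove Theorem \ref{main} for every Markov operator with $\gamma>0$. This includes all finite irreducible chains.

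For vectors $f,g$ in a Hilbert space, the area they span is
\[
\|f\wedge g\|=\big(\|f\|^2\|g\|^2-|\langle f,g\rangle|^2\big)^{1/2}.
\]
It is the norm of $f\wedge g$ in the exterior square. If $\|f\|=1$, it equals the distance from $g$ to $\mathbb Cf$.

The edge-expansion of a finite chain is
\[
h=\min_{0<m(S)\leq1/2}\ \frac1{m(S)}\sum_{x\in S,\ y\notin S}m(x)P(x,y)\ \leq1 .
\]
By stationarity, the reversible chain $(P+P^*)/2$ has the same edge-expansion. We need two classical results. The first is Cheeger's inequality for this reversible chain.

\begin{proposition}[{\cite{SJ}}]\label{cheeger}
For a finite chain and $f\in L^2_0$ we have $\re\langle f-Pf,f\rangle\geq\frac{h^2}{2}\|f\|^2$. In particular, $\gamma\geq h^2/2$.
\end{proposition}

\begin{proposition}[{Sz.-Nagy dilation theorem \cite[Chapter I]{SF}}]\label{dilation}
Let $P$ be a contraction of a Hilbert space $H$. There is a unitary operator $U$ on a Hilbert space containing $H$ such that $P^t$ is the compression of $U^t$ to $H$ for every integer $t\geq0$. Likewise, every strongly continuous contraction semigroup is the compression of a strongly continuous unitary group.
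\end{proposition}

\section{Proof of Theorem \ref{main}}

The argument rests on four lemmas. The first one holds in every probability space.

\begin{lemma}\label{plane}
Every two-dimensional subspace of $L^2$ contains a function $f$ with $\|f\|=1$ and $m(|f|)^2\leq8/9$.
\end{lemma}
\begin{proof}
Let $f_1,f_2$ be an orthonormal basis of the subspace. Put $f=a_1f_1+a_2f_2$, where $(a_1,a_2)$ is uniform on the unit sphere of $\mathbb C^2$. Since $|a_1|^2$ is uniform on $[0,1]$, unitary invariance gives $\mathbb E|a_1v_1+a_2v_2|=\frac23|v|$ for every $v\in\mathbb C^2$. Hence
\[
\mathbb E\,m(|f|)=\tfrac23\,m\Big(\sqrt{|f_1|^2+|f_2|^2}\Big)\leq\tfrac23\sqrt2 .\qedhere
\]
\end{proof}

For $|z|=1$, define $\varphi_z(w)=\gamma/(\gamma+1-\bar zw)$ and
\begin{equation}\label{Kz}
K_z=\varphi_z(P)=\big(I+\gamma^{-1}(I-\bar zP)\big)^{-1}=\frac{\gamma}{1+\gamma}\sum_{t\geq0}\frac{\bar z^{\,t}P^t}{(1+\gamma)^t}.
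\end{equation}
The next lemma is the only place in this section where the positivity of $P$ is used.

\begin{lemma}\label{area}
For every $|z|=1$, the operator $K=K_z$ is a contraction, and
\begin{equation}\label{areaeq}
\|Kf\wedge Kg\|\leq\tfrac{35}{36}\,\|f\wedge g\|\qquad\text{for all }f,g.
\end{equation}
\end{lemma}
\begin{proof}
The series in (\ref{Kz}) shows that $K_1$ is a Markov operator and that $|K_zf|\leq K_1|f|$. So $K_z$ is a contraction. If $g\in L^2_0$, then $u=K_1g\in L^2_0$, and
\[
\|g\|^2=\|u\|^2+2\gamma^{-1}\re\langle u-Pu,u\rangle+\gamma^{-2}\|u-Pu\|^2\geq2\|u\|^2 .
\]
Splitting $|f|$ into its mean and a function in $L^2_0$, we obtain for $\|f\|=1$
\[
\|K_zf\|^2\leq\big\|K_1|f|\big\|^2\leq m(|f|)^2+\tfrac12\big(1-m(|f|)^2\big).
\]
By Lemma \ref{plane}, every plane has an orthonormal basis $f,g$ with $\|K_zf\|^2\leq17/18\leq(35/36)^2$. As $\|K_zg\|\leq1$, (\ref{areaeq}) holds for this basis. A linear change of the pair $f,g$ multiplies both sides by the modulus of its determinant, so (\ref{areaeq}) holds for all pairs.
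\end{proof}

An operator satisfying (\ref{areaeq}) can almost preserve length in one direction only. This makes its spectrum near the unit circle stable.

\begin{lemma}\label{stable}
Let $K$ be a contraction of a Hilbert space satisfying (\ref{areaeq}).
\begin{itemize}
\item[\rm(a)] If $\|f\|=1$ and $\|Kf-f\|\leq\varepsilon\leq10^{-4}$, then $K$ has an eigenvalue $\zeta$ with $|\zeta-1|\leq2\varepsilon$.
\item[\rm(b)] If $\zeta$ is an eigenvalue with $|\zeta|\geq1-10^{-4}$, then the rest of the spectrum lies in the disc $|w|\leq0.973$. The spectral projection of $\zeta$ has rank one and norm at most $\sqrt2$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (b), let $f$ be a unit eigenvector for $\zeta$. In both cases write
\[
K=\begin{pmatrix}\alpha&b^*\\ v&B\end{pmatrix}
\]
with respect to the decomposition $\mathbb Cf\oplus f^\perp$. We have $|\alpha|\geq1-10^{-4}$ and $|\alpha|^2+\|b\|^2=\|K^*f\|^2\leq1$, so $\|b\|\leq1/50$.

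Let $g\perp f$ be a unit vector, so that $\|Bg\|=\|f\wedge Kg\|$. In case (a) this is at most $\|Kf\wedge Kg\|+\varepsilon$. In case (b) it equals $\|Kf\wedge Kg\|/|\zeta|$. In either case (\ref{areaeq}) gives $\|B\|\leq0.973$. Therefore
\begin{equation}\label{row}
\|b^*(w-B)^{-1}\|\leq\frac{1/50}{0.9998-0.973}\leq1\qquad\text{whenever }|w|\geq0.9998.
\end{equation}

(a) We have $|\alpha-1|\leq\varepsilon$ and $\|v\|\leq\varepsilon$. By (\ref{row}), the continuous map $w\mapsto\alpha+b^*(w-B)^{-1}v$ sends the disc $|w-1|\leq2\varepsilon$ into itself. It has a fixed point $\zeta$ by Brouwer's theorem, and $f+(\zeta-B)^{-1}v$ is an eigenvector of $K$ with eigenvalue $\zeta$.

(b) Now $v=0$ and $\alpha=\zeta$, so the spectrum of $K$ lies in the union of $\{\zeta\}$ and the spectrum of $B$. The residue of $(w-K)^{-1}$ at $\zeta$ is
\[
\begin{pmatrix}1&b^*(\zeta-B)^{-1}\\0&0\end{pmatrix}.
\]
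It has rank one, and its norm is at most $\sqrt2$ by (\ref{row}).
\end{proof}

The last lemma is a discrete, quantitative form of the Gearhart--Pr\"uss theorem. The method of proof is known; see Wei \cite{We} for a sharper statement in continuous time.

\begin{lemma}\label{parseval}
Let $T$ be a contraction of a Hilbert space and let $0<\beta\leq1$. Suppose that $\|(z-T)f\|\geq\beta\|f\|$ for all $f$ and all $|z|=1$. Then $\|T^t\|\leq2e^{-\beta t/15}$ for all $t\geq0$.
\end{lemma}
\begin{proof}
Put $N=\lceil4/\beta\rceil$ and $w_s=\max\{0,N-|s-N|\}$. For a vector $f$, let $x(z)=\sum_{s\geq0}\bar z^{\,s}w_sT^sf$. Then
\[
(I-\bar zT)x(z)=\sum_{s=1}^{2N}\bar z^{\,s}(w_s-w_{s-1})T^sf .
\]
Parseval's identity and the hypothesis give
\[
\beta^2\sum_{s}w_s^2\|T^sf\|^2\leq\sum_{s=1}^{2N}\|T^sf\|^2\leq2N\|f\|^2 .
\]
The sequence $\|T^sf\|$ is nonincreasing, and $\sum_sw_s^2\geq2N^3/3$. Hence $\|T^{2N}\|\leq\sqrt3/(\beta N)\leq1/2$. Since $2N\leq10/\beta$, we get $\|T^t\|\leq2\cdot2^{-\beta t/10}\leq2e^{-\beta t/15}$.
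\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: simplicity and separation.} For $\lambda\in\Lambda$, put $z_\lambda=\lambda/|\lambda|$ and
\[
\zeta_\lambda=\varphi_{z_\lambda}(\lambda)=\frac{\gamma}{\gamma+1-|\lambda|}\geq1-10^{-4}.
\]
The function $\varphi_{z_\lambda}$ is holomorphic and injective near the closed unit disc. It therefore maps the spectrum of $P$ bijectively onto that of $K_{z_\lambda}$, and corresponding isolated points have the same spectral projection. By Lemmas \ref{area} and \ref{stable}(b), $\lambda$ is an isolated simple eigenvalue with $\|E_\lambda\|\leq\sqrt2$.

Every other point $\lambda'$ of the spectrum satisfies $|\varphi_{z_\lambda}(\lambda')|\leq0.973$. Hence
\[
|z_\lambda-\lambda'|\geq\gamma\Big(\frac1{0.973}-1\Big)\geq0.027\,\gamma .
\]
For distinct $\lambda,\lambda'\in\Lambda$, it follows that $|\lambda-\lambda'|\geq\gamma/40$ and $|z_\lambda-z_{\lambda'}|\geq\gamma/40$. In particular $\Lambda$ is finite.

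\emph{Step 2: proof of (\ref{uncond}).} For $|w|=|z|=1$ we have $|\varphi_z(w)|^2\leq(1+|z-w|^2/\gamma^2)^{-1}$. On each of the two half circles starting at $w$, number the points $z_\lambda$ in order by $j=0,1,\dots$. The $j$-th point is at arc distance at least $j\gamma/40$ from $w$, hence at Euclidean distance at least $j\gamma/(20\pi)$. Thus
\[
\sum_{\lambda\in\Lambda}|\varphi_{z_\lambda}(w)|^2\leq2\sum_{j\geq0}\frac1{1+(j/20\pi)^2}\leq2+20\pi^2\leq200 .
\]
By Proposition \ref{dilation}, $K_z$ is the compression of $\varphi_z(U)$. The spectral theorem for $U$ then yields
\[
\sum_{\lambda\in\Lambda}\|K_{z_\lambda}f\|^2\leq200\|f\|^2,\qquad\sum_{\lambda\in\Lambda}\|K_{z_\lambda}^*g\|^2\leq200\|g\|^2 .
\]
Since $E_\lambda=\zeta_\lambda^{-2}K_{z_\lambda}E_\lambda K_{z_\lambda}$, we have $|\langle E_\lambda f,g\rangle|\leq\frac32\|K_{z_\lambda}f\|\,\|K_{z_\lambda}^*g\|$. The Cauchy--Schwarz inequality gives
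\begin{equation}\label{bessel}
\sum_{\lambda\in\Lambda}|\langle E_\lambda f,g\rangle|\leq300\,\|f\|\,\|g\|,
\end{equation}
which implies (\ref{uncond}).

\emph{Step 3: proof of (\ref{expansion}).} The operator $Q=I-\sum_{\lambda\in\Lambda}E_\lambda$ has norm at most $301$. It projects onto $H=\bigcap_{\lambda\in\Lambda}\ker E_\lambda$, which is invariant under $P$ and under every $K_z$. Put $\varepsilon=10^{-4}/3$. We claim that
\begin{equation}\label{resolvent}
\|(z-P)f\|\geq\varepsilon\gamma\|f\|\qquad\text{for all }f\in H,\ |z|=1 .
\end{equation}
Suppose that a unit vector $f\in H$ violates this. From $f-K_zf=\gamma^{-1}K_z(I-\bar zP)f$ we get $\|f-K_zf\|\leq\varepsilon$. Lemma \ref{stable}(a), applied to the restriction of $K_z$ to $H$, provides a nonzero $u\in H$ with $K_zu=\zeta u$ and $|\zeta-1|\leq2\varepsilon$. Then $Pu=\lambda u$, where
\[
|z-\lambda|=\gamma\,|\zeta^{-1}-1|\leq3\varepsilon\gamma=10^{-4}\gamma .
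\]
So $\lambda\in\Lambda$ and $E_\lambda u=u$, which contradicts $u\in H$. This proves (\ref{resolvent}).

By Lemma \ref{parseval} with $\beta=\varepsilon\gamma$, the restriction of $P^t$ to $H$ has norm at most $2e^{-10^{-6}\gamma t}$. As $P^t-\sum_\lambda\lambda^tE_\lambda=P^tQ$, we obtain (\ref{expansion}).

\emph{Step 4: proof of (\ref{decay}).} We have $1\in\Lambda$ and $E_1=E$. Every other $\lambda\in\Lambda$ has $|\lambda|\leq\rho$. The upper bound thus follows from (\ref{uncond}) and (\ref{expansion}). The lower bounds follow by testing on eigenfunctions, and from $\|f-P^tf\|\leq t\|f-Pf\|$.
\end{proof}

Since $\rho^t\geq1-t/\trel$, the lower bound in (\ref{decay}) gives $\trel\leq2t_2$ and $1/\gamma\leq2t_2$. Together with the upper bound and $\rho^t\leq e^{-t/\trel}$, this proves (\ref{t2}).

\begin{remark}
By Theorem \ref{main} and Proposition \ref{cheeger}, a finite chain has at most one eigenvalue, counted with multiplicity, within $h^2/20000$ of any given point of the unit circle. For an undirected graph and the point $-1$ this is, up to the constant, the bound $1+\mu_{n-1}\geq ch^2$ of \cite{LL}.
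\end{remark}

\section{On mixing in total variation}

In this section $V$ is finite and $d(t)=\max_x\|P^t(x,\cdot)-m\|_{\rm TV}$. Some state has mass at most $1/2$, so $\thit\geq1$. Hitting times enter through two lemmas. The first bounds $\gamma$ from below.

\begin{lemma}\label{hitgap}
We have $\gamma\geq1/(10\,\thit)$.
\end{lemma}
\begin{proof}
Let $m(A)\geq1/2$, and let $R$ be the submatrix of $P$ indexed by $V\setminus A$. For $N=\lceil4\thit\rceil$, Markov's inequality gives $R^N\mathbf1\leq1/4$. Hence $|R^Nf|^2\leq\frac14R^N|f|^2$, and integration against $m$ yields $\|R^N\|\leq1/2$. The nonnegative matrix $G_A=\sum_{t\geq0}R^t$ therefore has norm at most $2N\leq10\thit$.

Let $f$ be real with median zero, and take $A=\{f\leq0\}$. On $V\setminus A$ we have $f_+\leq Rf_++|f-Pf|$. Iterating gives $f_+\leq G_A|f-Pf|$ there, and so
\[
\|f_+\|\leq10\thit\,\big\|(f-Pf)\mathbf1_{\{f>0\}}\big\| .
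\]
The same argument applies to $-f$. Thus $\|f-Ef\|\leq\|f\|\leq10\thit\|f-Pf\|$. The two outer expressions do not change when a constant is added to $f$, so the inequality between them holds for all real $f$. It extends to complex $f$ by taking real and imaginary parts.\end{proof}

The second lemma shows that, from any starting point, most of the mass soon has a density bounded by a power of $\thit$.

\begin{lemma}\label{warm}
For $N=\lceil8\thit\rceil$ and every $t\geq0$,
\[
d(N+t)\leq\tfrac18+(N+1)\|P^t-E\| .
\]
\end{lemma}
\begin{proof}
Fix $x$ and let
\[
A=\Big\{y:\sum_{s=0}^NP^s(x,y)\leq2(N+1)m(y)\Big\}.
\]
Summing over $y\notin A$ shows that $m(A)\geq1/2$. Hence $\mathbb P_x(\tau_A>N)\leq1/8$. For $s\leq N$, the measure $\nu_s(y)=\mathbb P_x(\tau_A=s,X_s=y)$ is at most $2(N+1)m$. By stationarity,
\[
\nu:=\sum_{s=0}^N\nu_sP^{N-s}\leq2(N+1)^2m .
\]
So the density $g$ of $\nu$ satisfies $\|g\|^2\leq2(N+1)^2m(g)\leq2(N+1)^2$.

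By the Markov property, $P^N(x,\cdot)=\nu+\nu'$, where $\nu'\geq0$ has mass at most $1/8$. The density of $\nu P^t$ is $(P^*)^tg$. Therefore
\[
\|P^{N+t}(x,\cdot)-m\|_{\rm TV}\leq\tfrac18+\tfrac12\big\|((P^*)^t-E)g\big\|\leq\tfrac18+(N+1)\|P^t-E\| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of (\ref{tveq})]
By (\ref{decay}) and Lemma \ref{hitgap},
\[
\|P^t-E\|\leq902\exp\Big(-\frac{t}{\trel+10^7\thit}\Big).
\]
Inserting this in Lemma \ref{warm} gives the upper bound.

For the lower bound, we may assume $\tmix<\infty$. From any state, the chain lies in a given set of mass at least $1/2$ after $\tmix$ steps with probability at least $1/4$. Hence $\thit\leq4\tmix$. Evaluating an eigenfunction where its modulus is largest gives $\rho^t\leq2d(t)$. Thus $1-\tmix/\trel\leq\rho^{\tmix}\leq1/2$, that is, $\trel\leq2\tmix$.
\end{proof}

The following example completes the proof of Theorem \ref{tv}. It uses random generators in the manner of Alon and Roichman \cite{AR}.

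\begin{eg}
Let $n$ be large and $k=\lceil40\log n\rceil$. There are $s_1,\dots,s_k\in\mathbb Z_n$ with
\[
\Big|\frac1k\sum_{i=1}^k\chi(s_i)\Big|\leq\frac12\qquad\text{for every nontrivial character }\chi .
\]
Indeed, by Hoeffding's inequality a uniformly random choice fails with probability at most $4ne^{-k/16}<1$.

Consider the walk on $\mathbb Z_n$ that adds $1$ at every step and, with probability $1/n$, also jumps by a uniformly chosen $s_i$. Its nontrivial eigenvalues have modulus at most $1-1/(2n)$, so $\trel\leq2n$. With probability at least $1/4$, the next $n$ steps contain no jump and visit every state. So $\thit\leq4n$.

Let $j=\lfloor\varepsilon k\rfloor$, where $\varepsilon>0$ is an absolute constant so small that $\binom{k+j}{j}\leq n/4$ for all large $n$. If $t\leq jn/4$, then with probability at least $3/4$ there are at most $j$ jumps up to time $t$. On this event $X_t-X_0-t$ takes at most $\binom{k+j}{j}$ values, so $d(t)\geq1/2$. Hence
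\[
\tmix\geq cn\log n\geq c'(\thit+\trel)\log(2\thit).
\]
Since $\tmix/(\thit+\trel)\to\infty$, (\ref{tveq}) also shows that $\thit\to\infty$.
\end{eg}

\section{On aperiodic vertex-transitive digraphs}

Li and Liu \cite{LL} used the fact that a simple eigenvalue of a vertex-transitive graph comes from a character. Theorem \ref{main} makes this available at every point of the unit circle.

\begin{proposition}\label{character}
Let $P$ be a finite irreducible chain which is invariant under a group $\Gamma$ acting transitively on $V$, and fix $o\in V$. Every $\lambda\in\Lambda$ has an eigenfunction of the form $f(go)=\chi(g)$, where $\chi:\Gamma\to\mathbb C^*$ is a homomorphism with $|\chi|=1$.
\end{proposition}
\begin{proof}
Let $f$ be an eigenfunction for $\lambda$. Since $\lambda$ is simple, for each $g\in\Gamma$ there is a number $\chi(g)$ with $f(gx)=\chi(g)f(x)$ for all $x$. The map $\chi$ is multiplicative, and $|\chi|=1$ because $g$ permutes $V$. By transitivity $f(o)\neq0$, and we normalize so that $f(o)=1$.
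\end{proof}

For random walks on groups, the only eigenvalues that matter are thus those of the abelianization.

\begin{corollary}
Consider an irreducible random walk on a finite group $\Gamma$ with an arbitrary step distribution $\mu$. Let
\[
t_{\rm ab}=\max_{\chi\neq1}\Big(1-\Big|\sum_{g}\mu(g)\chi(g)\Big|\Big)^{-1},
\]
where $\chi$ runs over the nontrivial one-dimensional characters, and $t_{\rm ab}=0$ if there are none. Then
\[
t_2\asymp\frac1\gamma+t_{\rm ab}\qquad\text{and}\qquad\tmix\leq C(\thit+t_{\rm ab})\log(2\thit).
\]
\end{corollary}
\begin{proof}
Proposition \ref{character} gives $t_{\rm ab}\leq\trel\leq\max\{t_{\rm ab},10^4/\gamma\}$. Now apply (\ref{t2}), (\ref{tveq}) and Lemma \ref{hitgap}.
\end{proof}

In particular, on a nonabelian finite simple group every irreducible random walk has $t_2\asymp1/\gamma$, without any laziness or symmetry assumption.

\begin{proof}[Proof of (\ref{transeq})]
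By (\ref{decay}) and Proposition \ref{cheeger}, it suffices to prove the bound on $1-\rho$. Eigenvalues outside $\Lambda$ satisfy $1-|\lambda|\geq h^2/20000$. So let $\lambda\in\Lambda\setminus\{1\}$, and put $\varepsilon=1-|\lambda|$ and $z=\lambda/|\lambda|$. Aperiodicity gives $\varepsilon>0$.

Take $f$ and $\chi$ from Proposition \ref{character}, and let $y$ be a uniformly random out-neighbour of $o$. For every $q\geq1$, the function $f^q$ is an eigenfunction with eigenvalue $\mathbb Ef(y)^q$. In particular $\lambda=\mathbb Ef(y)$, so that $\mathbb E|f(y)-z|^2=2\varepsilon$. By the pigeonhole principle there is an integer $q$ with
\[
1\leq q\leq4\pi/h\leq13/h\qquad\text{and}\qquad|z^q-1|\leq h/2 .
\]

Suppose first that $\chi^q\neq1$. Then $f^q$ has mean zero, and Proposition \ref{cheeger} gives
\[
\mathbb E|f(y)^q-1|^2=2\big(1-\re\mathbb Ef(y)^q\big)\geq h^2 .
\]
On the other hand, $|f(y)^q-1|\leq q|f(y)-z|+h/2$. Hence $h\leq q\sqrt{2\varepsilon}+h/2$, and
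\[
\varepsilon\geq\frac{h^2}{8q^2}\geq\frac{h^4}{1352}.
\]

Suppose now that $\chi^q=1$. Then $f$ takes values in the $q$-th roots of unity, and two distinct such roots are at distance at least $4/q$. Since $\varepsilon>0$, $f$ is not constant on the out-neighbours of $o$. So $d\geq2$, and at least $2(d-1)$ ordered pairs $y,y'$ of out-neighbours have $f(y)\neq f(y')$. Therefore
\[
2\varepsilon\geq1-|\lambda|^2=\frac1{2d^2}\sum_{y,y'}|f(y)-f(y')|^2\geq\frac{8}{dq^2},
\]
which gives $\varepsilon\geq h^2/(43d)$.
\end{proof}

Two families of Cayley digraphs show that the bound is optimal, which completes the proof of Corollary \ref{transitive}. For both we use the following standard facts about a set $A$ containing at most half of a finite abelian group. The function $x\mapsto|(A+x)\setminus A|$ is even and subadditive, and its average is at least $|A|/2$.

\begin{eg}
Take $\mathbb Z_{k^2}$ with generators $k$ and $k+1$. Then $1-\rho=1-\cos(\pi/k^2)\leq5/k^4$. Every element is a sum of at most $2k$ generators and their negatives, so $h\geq1/(8k)$. Thus $1-\rho\leq Ch^4$, with $d=2$ and $k$ arbitrarily large.
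\end{eg}

\begin{eg}
For $q\geq3$ and $d\geq2$, take $\mathbb Z_q\times\mathbb Z_{d-1}$ with the $d$ generators in $S_0\cup\{(2,0)\}$, where $S_0=\{1\}\times\mathbb Z_{d-1}$. There are closed walks of lengths $q$ and $q-1$, so the graph is aperiodic. The character $(a,b)\mapsto e^{2\pi ia/q}$ gives
\[
1-\rho\leq\frac{1-\cos(2\pi/q)}{d}\leq\frac{20}{dq^2}.
\]
Let $j$ be uniform in $\{1,\dots,q\}$. A sum of $j$ independent uniform elements of $S_0$ is uniform on the group, so $h\geq1/(4q)$. Thus $1-\rho\leq Ch^2/d$.
\end{eg}

\section{On Markov semigroups}\label{semigroups}

Let $(P_t)_{t\geq0}$ be a strongly continuous semigroup of Markov operators on $L^2(m)$, with generator $\mathcal L$ and domain $\mathcal D$. In this section we put
\begin{align*}
\gamma&=\inf\{\|\mathcal Lf\| : f\in\mathcal D\cap L^2_0,\ \|f\|=1\},\\
\delta&=\inf\{-\re\lambda : \lambda\text{ is an eigenvalue of }\mathcal L\text{ on }L^2_0\},
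\end{align*}
with $\delta=\infty$ if there is no such eigenvalue.

\begin{theorem}\label{cont}
For every $t>0$,
\begin{equation}\label{conteq}
\|P_t-E\|\leq300\,e^{-\delta t}+602\,e^{-10^{-6}\gamma t}.
\end{equation}
In particular, $\|P_t-E\|$ decays exponentially if and only if the spectrum of $\mathcal L$ on $L^2_0$ lies in a half-plane $\re\lambda\leq-a$ with $a>0$.
\end{theorem}
\begin{proof}
We may assume that $\gamma>0$. For $\omega\in\mathbb R$, replace (\ref{Kz}) by
\[
K_\omega=\gamma(\gamma+i\omega-\mathcal L)^{-1}=\gamma\int_0^\infty e^{-(\gamma+i\omega)t}P_t\,dt .
\]
Then $K_0$ is a Markov operator and $|K_\omega f|\leq K_0|f|$. Since $\re\langle\mathcal Lu,u\rangle\leq0$, the proof of Lemma \ref{area} applies with $-\mathcal L$ in place of $I-P$. So each $K_\omega$ is a contraction satisfying (\ref{areaeq}). Its eigenvectors are those of $\mathcal L$, the eigenvalue $\lambda$ of $\mathcal L$ corresponding to $\gamma/(\gamma+i\omega-\lambda)$.

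Let $\Lambda$ be the set of eigenvalues of $\mathcal L$ with $\re\lambda\geq-10^{-4}\gamma$. For $\lambda\in\Lambda$, let $\omega_\lambda$ be its imaginary part, and let $E_\lambda$ be the spectral projection of $K_{\omega_\lambda}$ at $\gamma/(\gamma-\re\lambda)$. As in Step 1, $E_\lambda$ has rank one and norm at most $\sqrt2$, and the numbers $\omega_\lambda$ are $\gamma/40$-separated. The $E_\lambda$ commute with the semigroup and with each other, and they have distinct ranges. Hence $E_\lambda E_{\lambda'}=0$ for $\lambda\neq\lambda'$. Also $P_tE_\lambda=e^{\lambda t}E_\lambda$ and $E_0=E$.

For every real $y$ we have
\[
\sum_{\lambda\in\Lambda}\frac{1}{1+(\omega_\lambda-y)^2/\gamma^2}\leq2+40\pi\leq200 .
\]
Using the unitary group from Proposition \ref{dilation}, Step 2 again gives (\ref{bessel}). The set $\Lambda$ may now be infinite, but by (\ref{bessel}) the series $\sum a_\lambda E_\lambda$ converges weakly for bounded coefficients and satisfies (\ref{uncond}). Thus $Q=I-\sum_\lambda E_\lambda$ has norm at most $301$ and maps into the closed invariant subspace $H=\bigcap_\lambda\ker E_\lambda$.

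With $\beta=10^{-4}\gamma/3$, the argument for (\ref{resolvent}) gives
\[
\|(i\omega-\mathcal L)f\|\geq\beta\|f\|\qquad\text{for all }f\in\mathcal D\cap H,\ \omega\in\mathbb R .
\]
Let $N=4/\beta$ and $w(s)=\max\{0,N-|s-N|\}$. For $f\in\mathcal D\cap H$, the vector $x(\omega)=\int_0^\infty e^{-i\omega s}w(s)P_sf\,ds$ lies in $\mathcal D\cap H$. Integration by parts gives
\[
(i\omega-\mathcal L)x(\omega)=\int_0^\infty e^{-i\omega s}w'(s)P_sf\,ds .
\]
By Plancherel's theorem, $\frac23\beta^2N^3\|P_{2N}f\|^2\leq2N\|f\|^2$. Since $\mathcal D\cap H$ is dense in $H$, the restriction of $P_{2N}$ to $H$ has norm at most $1/2$. Hence $\|P_tQ\|\leq602\,e^{-10^{-6}\gamma t}$. The identity
\[
P_t-E=\sum_{\lambda\in\Lambda\setminus\{0\}}e^{\lambda t}E_\lambda+P_tQ
\]
now proves (\ref{conteq}).

If the spectrum on $L^2_0$ lies in $\re\lambda\leq-a$, then $\delta\geq a$. Moreover $\mathcal L$ has a bounded inverse on $L^2_0$, so $\gamma>0$, and (\ref{conteq}) gives exponential decay. Conversely, if $\|P_t-E\|\leq Me^{-at}$, then the Laplace transform of $P_t$ on $L^2_0$ converges for $\re\lambda>-a$ and is the resolvent there.
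\end{proof}

\begin{remark}
Weis \cite{Ws} proved that the growth bound of a positive semigroup on $L^p$ equals the spectral bound of its generator. That theorem does not apply to the restriction to $L^2_0$, which is not a positive semigroup. Theorem \ref{cont} shows that a gap in the spectrum is still enough for exponential convergence.
\end{remark}

\end{document}
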